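\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\TTd}{\mathbb T^d}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\epsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\MFT}{\mathrm{MFT}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\begin{document}
\title[The Stick-Breaking Process: LDP and Gradient Flow]{The Stick-Breaking Process and the Porous Medium Equation: Large Deviations and Gradient Flow with Nonlocal Transport}
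\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A full dynamical large deviation principle is proven for the stick-breaking process, whose hydrodynamic limit is the porous medium equation. It holds in every dimension $d\ge2$ for the exponents $2-2/d<\alpha\le2$, which include the original model $\alpha=2$. The rate function is not the one predicted by macroscopic fluctuation theory. Besides driving a current, the system can remove mass at any point and reinsert it at any other, paying only the entropy of the removal. The upper bound comes from a local entropy inequality, whose test functions are built from marginals of the tilted law on the level sets of a macroscopic function. As a consequence, the gradient flow structure selected by this model is identified, and is found to have a rate-independent part.
\end{abstract}
\maketitle

\section{Introduction}

The large deviations of a particle system select one of the many gradient flow structures of its hydrodynamic limit. For the porous medium equation (PME)
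\begin{equation}\label{PME}
\partial_tu=\tfrac1\alpha\Delta u^\alpha,\qquad x\in\TTd,
\end{equation}
Gess and Heydecker \cite{GH1,GH2} carried this out for a zero-range process whose particle size is sent to zero along with the lattice spacing. The \emph{stick-breaking process} \cite{SU,ES,FIS} produces \eqref{PME} under diffusive scaling alone. Its large deviations are singled out in \cite[Section 2]{GH1} as a much harder problem: the equilibria have only exponential tails, so a macroscopic mass can be concentrated at finite cost. We solve this problem in dimensions $d\ge2$, for the original model and for a range of other exponents.

Each site $x$ of $(\mathbb Z/N\mathbb Z)^d$ carries a stick of length $\eta(x)\ge0$, from which pieces break off and join a neighbouring stick. With $c_\alpha=1/\Gamma(\alpha+1)$, the generator is
\begin{equation}\label{gen}
\mathcal L_NF(\eta)=c_\alpha N^2\sum_x\sum_{y\sim x}\int_0^{\eta(x)}z^{\alpha-2}\big(F(\eta-z1_x+z1_y)-F(\eta)\big)\,dz .
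\end{equation}
Throughout, we assume that
\begin{equation}\label{hyp}
d\ge2,\qquad 2-\tfrac2d<\alpha\le2,
\end{equation}
and we set $\beta=(\alpha-1)/2$ and $\gamma=\alpha-2+2/d>0$. For $\rho\in C(\TTd,(0,\infty))$, let $\nu^N_\rho$ be the law of independent exponential lengths with means $\rho(x/N)$. It is reversible when $\rho$ is constant.

Fix $T<\infty$. Let $\cX$ be the space of triples $\pi=(\pi_0,\pi_\bullet,\pi_T)$, where $\pi_0,\pi_T$ are nonnegative measures on $\TTd$ with a common mass $M<\infty$, and $\pi_\bullet$ is a nonnegative measure on $[0,T]\times\TTd$ with time marginal $M\,dt$. We give $\cX$ the weak topology, and record the process as
\[
\pi^N=\big(\pi^N_0,\ \pi^N_t(dx)\,dt,\ \pi^N_T\big)\in\cX,\qquad \pi^N_t=N^{-d}\sum_x\eta_t(x)\delta_{x/N}.
\]
We write $u^0,u^T$ for the densities of the absolutely continuous parts of $\pi_0,\pi_T$. The static cost is
\[
\cH_\rho(\pi_0)=\langle 1/\rho,\pi_0\rangle-1-\int\log(u^0/\rho),\qquad \cH:=\cH_1\ge0.
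\]

\step{Large Deviations.} Macroscopic fluctuation theory (MFT) \cite{MFT} assigns to a smooth positive path $u$ the cost $\cJ_\MFT(u)=\frac14\inf\|g\|_{L^2_{t,x}}^2$. The infimum is over the $g$ for which the skeleton equation
\begin{equation}\label{Sk}
\partial_tu=\tfrac1\alpha\Delta u^\alpha-\nabla\cdot\big(u^{(\alpha+1)/2}g\big)+u\mu
\end{equation}
holds with $\mu=0$. The correct rate function turns out to allow any finite signed measure $\mu$ on $[0,T]\times\TTd$, and to charge only its negative part $\mu_-$. Since paths in $\cX$ conserve mass, this term describes mass which disappears in one place and reappears at once in another.

We give \eqref{Sk} a meaning by dividing by $u$. Call $\pi\in\cX$ \emph{nondegenerate} if $\pi_\bullet=u\,dt\,dx$ with $u^\beta\in L^2_tH^1_x$, and $u,u^0,u^T$ are bounded away from $0$. For such $\pi$, and $\psi\in C^1([0,T]\times\TTd)$, put
\[
\xi=\xi[u]:=u^{\beta-1}\nabla u=\beta^{-1}\nabla u^\beta,\qquad V_\psi:=\psi\xi-u^\beta\nabla\psi .
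\]
We say that $(g,\mu)$ solves \eqref{Sk} for $\pi$ if $g\in L^2_{t,x}$ and, for all such $\psi$,
\begin{equation}\label{weak}
\langle\psi_T,\log u^T\rangle-\langle\psi_0,\log u^0\rangle-\iint\partial_t\psi\log u+\iint(g-\xi)\cdot V_\psi=\int\psi\,d\mu .
\end{equation}
The dynamic cost is
\begin{equation}\label{J}
\cJ(\pi)=\inf\Big\{\tfrac14\|g\|^2_{L^2_{t,x}}+\|\mu_-\|:\ (g,\mu)\text{ solves \eqref{Sk} for }\pi\Big\},
\end{equation}
where $\|\mu_-\|$ is the total mass. We set $\cJ(\pi)=\infty$ if $\pi$ is not nondegenerate. Paths which touch the vacuum are included by adding a constant density $\delta$ to each component:
\begin{equation}\label{I}
\cI_\rho(\pi)=\lim_{\delta\downarrow0}\big(\cH_\rho(\pi_0+\delta)+\cJ(\pi+\delta)\big).
\end{equation}

\begin{theorem}[Large Deviations Principle]\label{T1}
Assume \eqref{hyp} and let $\eta_0\sim\nu^N_\rho$. The limit \eqref{I} exists in $[0,\infty]$, and equals $\cH_\rho(\pi_0)+\cJ(\pi)$ if $\pi$ is nondegenerate. The function $\cI_\rho$ has compact sublevel sets in $\cX$, and for all closed $\mathcal C\subset\cX$ and open $\cU\subset\cX$,
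\begin{align}
\limsup_N N^{-d}\log\PP(\pi^N\in\mathcal C)&\le-\inf_{\mathcal C}\cI_\rho,\label{UB}\\
\liminf_N N^{-d}\log\PP(\pi^N\in\cU)&\ge-\inf_{\cU}\cI_\rho.\label{LB}
\end{align}
\end{theorem}

\step{A local entropy approach to the upper bound.} The classical upper bound \cite{KOV,KL} uses exponential martingales of linear functionals $\langle H,\pi^N_t\rangle$. It cannot work here, because it would give $\cJ_\MFT$ on smooth paths, and this is false by Theorem \ref{T3} below. We test instead with an entropy, localised by a weight $\psi$. The macroscopic functional which results is
\begin{equation}\label{Xi}
\Xi(\psi,\pi)=\langle\psi_0,\log u^0\rangle-\langle\psi_T,\log u^T\rangle+\iint\big(\partial_t\psi\log u+\xi\cdot V_\psi-|V_\psi|^2\big).
\end{equation}

\begin{theorem}[Local Entropy Inequality]\label{T2}
Assume \eqref{hyp} and let $\eta_0\sim\nu^N_1$. Let $\pi\in\cX$ and $c_0<\infty$ be such that $\limsup_NN^{-d}\log\PP(\pi^N\in\cU)\ge-c_0$ for every neighbourhood $\cU$ of $\pi$. Then every neighbourhood of $\pi$ contains a nondegenerate $\pi^*$ such that
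\[
\cH(\pi_0^*)+\Xi(\psi,\pi^*)\le c_0\qquad\text{for all }\psi\in C^1([0,T]\times\TTd,[0,1]).
\]
\end{theorem}

The proof has two main ideas. First, the dynamics contract in $\ell^1$, so tilting by a Lipschitz functional of the path gives one-time densities $f_t$ whose logarithms are Lipschitz, uniformly in $N$. Second, we order the sites by decreasing $\psi_t$ and use the test function
\[
F_t=\int_0^1\log f_t^{\{\psi_t>l\}}\,dl,
\]
where $f^\Lambda$ is the marginal of $f$ on $\Lambda$. Jumps inside a level set are then handled by reversibility alone, however far the configuration is from local equilibrium. Jumps across its boundary carry a weight of order $1/N$, and only these have to be identified.

\step{From Large Deviations to Gradient Flows.} The last theorem puts the rate function in energy-dissipation form, and determines exactly where the prediction of MFT is correct.

\begin{theorem}\label{T3}
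Assume \eqref{hyp}.
\begin{enumerate}[label=\roman*)]
\item $\cI_\rho$ is the lower semicontinuous envelope in $\cX$ of $\cH_\rho(u_0)+\cJ_\MFT(u)$, defined on smooth positive paths.
\item For nondegenerate $\pi$,
\begin{equation}\label{EDI}
\cJ(\pi)=\tfrac12\big(\cH(\pi_T)-\cH(\pi_0)\big)+\tfrac14\|\xi\|_{L^2_{t,x}}^2+\inf\Big\{\tfrac14\|\theta\|_{L^2_{t,x}}^2+\tfrac12\|\mu\|\Big\}.
\end{equation}
The infimum is over solutions of $\partial_tu+\nabla\cdot(u^{(\alpha+1)/2}\theta)=u\mu$, meaning \eqref{weak} with $\theta$ in place of $g-\xi$.
\item Let $u>0$ and $H$ be smooth, with $\partial_tu=\frac1\alpha\Delta u^\alpha-2\nabla\cdot(u^{\alpha+1}\nabla H)$. Then $\cJ(u)=\cJ_\MFT(u)$ if
\begin{equation}\label{crit}
H(t,y)-H(t,x)\le 1/u(t,x)\qquad\text{for all }t,x,y,
\end{equation}
and $\cJ(u)<\cJ_\MFT(u)$ otherwise.
\item For smooth positive profiles $v,v'$ of equal mass,
\[
\lim_{T\downarrow0}\ \inf\{\cI_\rho(\pi):\pi_0=v,\ \pi_T=v'\}=\cH_\rho(v)+\int\log_+(v/v').
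\]
\end{enumerate}
\end{theorem}

The dissipation in \eqref{EDI} combines the Riemannian structure of mobility $u^{\alpha+1}$ with a rate-independent one, in which a jump from $v$ to $v'$ has length $\frac12\|\log v-\log v'\|_{L^1}$. By iv), a macroscopic change in an arbitrarily short time has bounded cost. The process is therefore not exponentially tight in the Skorokhod topology, which is the reason for working in $\cX$.

\subsection{Plan of the Paper} Section \ref{S2} reviews related work, and Section \ref{S3} collects preliminaries. Sections \ref{S4}--\ref{S6} prove Theorem \ref{T2}. Section \ref{S7} is deterministic, and approximates paths of finite cost by smooth ones. The bounds \eqref{UB} and \eqref{LB} are completed in Sections \ref{S8} and \ref{S9}, and Theorem \ref{T3} in Section \ref{S10}.

\section{Discussion \& Literature Review}\label{S2}

\step{1. Large deviations around the PME.} The stick-breaking process was introduced for $\alpha=2$ by Suzuki and Uchiyama \cite{SU}. Its hydrodynamic limit was studied further by Ekhaus and Sepp\"al\"ainen \cite{ES}, and extended to other exponents by Feng, Iscoe and Sepp\"al\"ainen \cite{FIS}. We know of no earlier dynamical large deviation principle for it. For zero-range processes, matching bounds are proven in \cite{GH1,GH2,FGH}, using the theory of the skeleton equation of Fehrman and Gess \cite{FG}. In those works the entropy is superlinear and the rate function is that of MFT.

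\step{2. Models with exponential equilibria.} The linear Kipnis--Marchioro--Presutti model has the same equilibria as \eqref{gen}. Its MFT functional and gradient flow were derived formally in \cite{BGL,PRV}. The work closest to ours is by Heydecker \cite{H}, who proves the MFT lower bound on smooth paths for that model, and shows that discontinuous paths have finite rate when $d\ge2$. No upper bound is given there. We take three ideas from \cite{H}: a path space of space-time measures, transport by rapidly moving spikes, and a truncated tilt in the lower bound. Lemma \ref{jump} combines moving spikes with time-reversed relaxation to find the exact price of a jump.

\step{3. Entropy methods.} Entropies of marginals and their boundary fluxes go back to Holley and Stroock \cite{HS}. Local entropies were used by Jensen and Varadhan \cite{V} for an upper bound in the hyperbolic scaling, where the rate is also one part of a signed measure of entropy production. In the diffusive scaling, the boundary terms are needed to second order and interact with the bulk dissipation. The level-set test function and inequality \eqref{edge} are designed for this. Section \ref{S5} is a conditional version of the one- and two-block estimates \cite{GPV,KL}. Monotone couplings and $H^{-1}$ estimates for stick processes come from the hydrodynamic literature \cite{ES,FIS}.

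\step{4. The hypothesis \eqref{hyp}.} The condition $\alpha\le2$ gives the $\ell^1$-contraction in Lemma \ref{reg}. The condition $\gamma>0$ makes the lengths uniformly integrable in space-time, and so excludes concentrations of mass which persist for a positive time. The condition $d\ge2$ makes the motion of a spike free. The cases $d=1$, $\alpha>2$ and $\alpha\le2-2/d$ are not settled here.

\section{Preliminaries}\label{S3}

\subsection{Formal Definitions.} Functions on $\TTd$ are evaluated on the lattice at $x/N$, and lattice functions are identified with step functions. We write $\|\eta\|_1=|\eta|=\sum_x|\eta(x)|$ and
\[
\langle G\rangle_N=N^{-d}\sum_xG(x),\qquad \av{G}=\int_0^T\langle G_t\rangle_N\,dt .
\]
The norm $\|\cdot\|_*$ on measures is dual to the functions bounded by $1$ with Lipschitz constant at most $1$. Summing it over the three components gives a metric $\mathsf d$ for $\cX$. Constants $C,c>0$ do not depend on $N$ unless this is indicated. Until Section \ref{S10}, we take $\rho=1$, so that $\PP$ is stationary and reversible.

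For an edge $e=\{x,y\}$ with $y=x+e_i$, write $a=\eta(x)$, $b=\eta(y)$ and $s=a+b$. A jump is described by the amount $z\in(-a,b)$ gained by $x$. It leads to $\eta'=\eta+z(1_x-1_y)$, and a prime denotes evaluation at $\eta'$. The measure $\mathfrak m_e=c_\alpha|z|^{\alpha-2}dz\,d\eta$ is invariant under the reversal $(\eta,z)\mapsto(\eta',-z)$. The words \emph{symmetric} and \emph{antisymmetric} refer to this map. For a probability density $f$ with respect to Lebesgue measure, set
\[
\EE^e[Z]=\int Zf\,d\mathfrak m_e,\qquad \cD_e=\int\big(\sqrt{f'}-\sqrt f\big)^2d\mathfrak m_e,\qquad D=N^{2-d}\sum_e\cD_e .
\]
For antisymmetric $Z$ we have $\EE^e[Z]=\frac12\int Z(f-f')\,d\mathfrak m_e$, and so
\begin{equation}\label{CS}
|\EE^e[Z]|\le\big(\cD_e\,\EE^e[Z^2]\big)^{1/2}.
\end{equation}

Let $\Phi_K(a)=\frac{c_\alpha}{\alpha}(a\wedge K)^\alpha$ and $\mathsf s_K(a)=\frac{c_\alpha}{\alpha+1}(a\wedge K)^{\alpha+1}$. Then
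\begin{equation}\label{mom}
\begin{split}
c_\alpha\int_{-a}^bz1_{|z|\le K}|z|^{\alpha-2}dz&=\Phi_K(b)-\Phi_K(a),\\
c_\alpha\int_{-a}^bz^21_{|z|\le K}|z|^{\alpha-2}dz&=\mathsf s_K(a)+\mathsf s_K(b).
\end{split}
\end{equation}
Write $q_r$ for the exponential density of mean $r$, and put $\Theta_K(r)=\int\Phi_Kq_r$ and $\sigma_K(r)=\int\mathsf s_Kq_r$. As $K\uparrow\infty$, we have $0<\Theta_K'(r)\uparrow r^{\alpha-1}$ and $0<\sigma_K(r)\uparrow r^{\alpha+1}$.

\subsection{Resampling.} For a finite set $W$ of sites, let $R_W$ resample the lengths in $W$ uniformly, given their sum. We write $R_{xy}=R_{\{x,y\}}$.

\begin{lemma}\label{doeblin}
If $|W|=n$ and $x\in W$, then every probability measure $f$ satisfies $\|f-R_Wf\|_1\le C_n\sum_{y\in W\setminus x}\|f-R_{xy}f\|_1$, in total variation.
\end{lemma}
\begin{proof}
Let $R$ apply all the $R_{xy}$ in a fixed order, twice. By scaling, suppose that the sum over $W$ is $1$. With probability at least $(2n)^{-n}$, the first sweep leaves mass at least $\frac12$ at $x$. The second sweep then gives the other lengths a joint density of at least $1$ on $[0,\frac1{2n}]^{n-1}$. This is Doeblin's condition, and $R$ preserves the uniform law. Hence $\|Rf-R_Wf\|_1\le(1-c_n)\|f-R_Wf\|_1$, which gives $c_n\|f-R_Wf\|_1\le\|f-Rf\|_1\le2\sum_y\|f-R_{xy}f\|_1$.
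\end{proof}

\subsection{Properties of $\cJ$.} We use three standard facts. Since $\beta\le1$,
\begin{equation}\label{tri}
|\xi[u+v]|\le|\xi[u]|+|\xi[v]| .
\end{equation}
The Gagliardo--Nirenberg inequality for $u^\beta$ gives
\begin{equation}\label{GN}
\int u^{1+\gamma}\le C_M\big(1+\|\xi[u]\|_{L^2_x}^2\big)\qquad\text{if }\int u\le M .
\end{equation}
Finally, for continuous $\chi\ge0$, the map $\pi_0\mapsto\langle\chi,\log u^0\rangle$ is weakly upper semicontinuous. Indeed, it is the infimum of $\langle\chi e^{-\phi},\pi_0\rangle+\langle\chi,\phi-1\rangle$ over continuous $\phi$.

\begin{lemma}\label{dual}
For nondegenerate $\pi$, we have $\cJ(\pi)=\sup\{\Xi(\psi,\pi):\psi\in C^1,\ 0\le\psi\le1\}$, and \eqref{EDI} holds.
\end{lemma}
\begin{proof}
If $(g,\mu)$ solves \eqref{Sk}, then
\begin{equation}\label{easy}
\Xi(\psi,\pi)=-\int\psi\,d\mu+\iint\big(g\cdot V_\psi-|V_\psi|^2\big)\le\|\mu_-\|+\tfrac14\|g\|^2 .
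\end{equation}
Conversely, suppose that the supremum $S$ is finite, and write $\Xi=\mathsf L(\psi)-\|V_\psi\|^2$ with $\mathsf L$ linear. Along a maximising sequence $\psi_n$, the parallelogram law shows that $V_{\psi_n}$ converges in $L^2_{t,x}$ to some $g/2$. In the inequality $\Xi((1-r)\psi_n+r\psi,\pi)\le S$, let $n\to\infty$ and differentiate at $r=0$. This gives
\[
\mathsf L(\psi)-\iint g\cdot V_\psi\le S-\tfrac14\|g\|^2\qquad(0\le\psi\le1).
\]
Applied to $1-\psi$, the same inequality bounds the left side from below. That side therefore equals $-\int\psi\,d\mu$ for a finite measure $\mu$ with $\|\mu_-\|\le S-\frac14\|g\|^2$, and this is \eqref{weak}.

For \eqref{EDI}, put $\theta=g-\xi$. Taking $\psi=1$ in \eqref{weak} gives $\int d\mu=\cH(\pi_0)-\cH(\pi_T)+\iint\theta\cdot\xi$. Now use $2\|\mu_-\|=\|\mu\|-\int d\mu$.
\end{proof}

For a positive solution of $\partial_tu+\nabla\cdot j=0$, define the action
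\[
\cA(u,j)=\tfrac14\iint\Big(|\xi[u]|^2+\frac{|j|^2}{u^{\alpha+1}}\Big).
\]
The last computation, with $\mu=0$, shows that smooth positive paths satisfy
\begin{equation}\label{sym}
\cH(u_0)+\cJ_\MFT(u)=\tfrac12\big(\cH(u_0)+\cH(u_T)\big)+\inf_j\cA(u,j).
\end{equation}
Let $\bar\cI$ be the lower semicontinuous envelope of this functional in $\cX$.

\begin{lemma}\label{lsc}
For all $\pi\in\cX$ and $\delta>0$, we have $\cH(\pi_0+\delta)+\cJ(\pi+\delta)\le\bar\cI(\pi)+\delta$.
\end{lemma}
\begin{proof}
Suppose that $\bar\cI(\pi)<\infty$, and take smooth paths converging to $\pi$ whose costs converge to $\bar\cI(\pi)$. Add $\delta$ to each, keeping the flux $j_n$, and call the result $u_n$. This decreases the action and increases $\cH$ by at most $\delta$.

By \eqref{sym}, both $\xi_n=\xi[u_n]$ and $\theta_n=j_n/u_n^{1+\beta}$ are bounded in $L^2_{t,x}$. Thus $\log u_n$ is bounded in $L^2_tH^1_x$, and $\partial_t\log u_n=-\nabla\cdot(u_n^\beta\theta_n)-\theta_n\cdot\xi_n$ is bounded in $L^1_tH^{-d-1}_x$. The Aubin--Lions--Simon lemma \cite{Si} makes $\log u_n$ precompact in $L^2_{t,x}$. By \eqref{GN}, it follows that $u_n$ converges in $L^1_{t,x}$, so $u_n^\beta$ converges strongly and $\xi_n$ weakly in $L^2_{t,x}$. In particular, $\pi+\delta$ is nondegenerate. Every term of
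\begin{equation}\label{total}
\begin{split}
\cH(\pi_0)+\Xi(\psi,\pi)={}&M-1-\langle1-\psi_0,\log u^0\rangle-\langle\psi_T,\log u^T\rangle+\iint\partial_t\psi\log u\\
&+\iint\big(\psi(1-\psi)|\xi|^2-(1-2\psi)u^\beta\xi\cdot\nabla\psi-u^{2\beta}|\nabla\psi|^2\big)
\end{split}
\end{equation}
is lower semicontinuous along the sequence, and Lemma \ref{dual} completes the proof.
\end{proof}

\section{Lipschitz Changes of Measure and \emph{a priori} Estimates}\label{S4}

A \emph{Lipschitz tilt} is a sequence of laws $d\QQ=Z^{-1}e^{-N^d\Psi}d\PP$ such that $\Psi\ge0$, $Z\ge e^{-CN^d}$ and
\[
N^d|\Psi(\eta_\bullet)-\Psi(\tilde\eta_\bullet)|\le C\Big(\|\eta_0-\tilde\eta_0\|_1+\|\eta_T-\tilde\eta_T\|_1+\int_0^T\|\eta_t-\tilde\eta_t\|_1dt\Big).
\]
Its relative entropy satisfies $H(\QQ|\PP)\le CN^d$. In Sections \ref{S4}--\ref{S6}, $\EE$ is expectation under $\QQ$, $f_t$ is the density of $\eta_t$, and $\bar u_t(x)=\EE\eta_t(x)$. For $x\notin\Gamma$, we write $p_{t,x}(\cdot\,|\eta_\Gamma)$ for the conditional density of $\eta_t(x)$ given the lengths in $\Gamma$.

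Since $f_t\le e^{CN^d-|\eta|}$, there is $M_1<\infty$ such that the event $\{|\eta|>M_1N^d\}$ contributes $O(e^{-N^d})$ to any fixed moment of $|\eta|$.

\begin{lemma}\label{reg}
There is $\lambda<\infty$ such that $\log f_t$ is $\lambda$-Lipschitz for $\|\cdot\|_1$, for all $N$ and $t$. Consequently, each $\log p_{t,x}(\cdot\,|\eta_\Gamma)$ is $\lambda$-Lipschitz, $p_{t,x}\le\lambda$, and $\bar u\ge1/(2\lambda)$. Moreover,
\begin{equation}\label{timelip}
|f_t(\eta)-f_r(\eta)|\le C_N|t-r|(1+|\eta|)^2e^{-|\eta|}.
\end{equation}
\end{lemma}
\begin{proof}
Give each directed edge $(x,y)$ Poisson marks $(t,h)$ of intensity $\frac{c_\alpha N^2}{\alpha-1}dt\,dh$ on $h>0$. At a mark, move the amount $z_h(a)=(a^{\alpha-1}-h)_+^{1/(\alpha-1)}$ from $x$ to $y$, where $a=\eta(x)$. This realises \eqref{gen}. Since $\alpha\le2$, we have $z_h'(a)=(z_h(a)/a)^{2-\alpha}\in[0,1]$ where $z_h>0$. Each update is therefore nonexpansive for $\|\cdot\|_1$.

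By reversibility, the past and the future given $\eta_t=\eta$ are independent copies of the process started from $\eta$. Let $(\zeta_r)_{r\in\mathbb R}$ be this two-sided process with $\zeta_0=\eta$. Then
\[
f_t(\eta)=Z^{-1}e^{-|\eta|}\,E\big[\exp\big(-N^d\Psi(\zeta_{\bullet-t})\big)\big].
\]
Using the same marks for two values of $\eta$ proves the first claim. It passes to marginals by integration. A density $p$ on $[0,\infty)$ with $\lambda$-Lipschitz logarithm satisfies $1\ge\int_a^\infty p\ge p(a)/\lambda$, so its mean is at least $1/(2\lambda)$. Finally, \eqref{timelip} follows from $E\|\zeta_{r+h}-\zeta_r\|_1\le C_N|h|(1+|\eta|)^2$.
\end{proof}

Let $\cP$ be the class of $\psi:[0,T]\times\TTd\to(0,1)$ which are polynomials in $t$ and trigonometric polynomials in $x$. Given $\psi\in\cP$ and $t$, order the sites by decreasing $\psi_t$, breaking ties lexicographically. Write $\eta_{\prec x}$ for the lengths at the sites before $x$. With $\Lambda_l=\{\psi_t>l\}$ and $f^\emptyset=1$, define
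\begin{align*}
F_t(\eta)&=\sum_x\psi_t(x)\log p_{t,x}(\eta(x)|\eta_{\prec x})=\int_0^1\log f_t^{\Lambda_l}(\eta)\,dl,\\
h_t(x)&=\EE\log p_{t,x}(\eta_t(x)|\eta_{t,\prec x}),\qquad \cE_t=N^{2-d}\sum_e\EE^e_t\big[e^{F_t'-F_t}-1\big].
\end{align*}
Comparison with the density $q_{\bar u}$, and Lemma \ref{reg}, give
\begin{equation}\label{gibbs}
-\bar u\le-1-\log\bar u\le h\le\log\lambda .
\end{equation}

\begin{lemma}\label{master}
For every $\psi\in\cP$,
\begin{equation}\label{eq:master}
N^{-d}H(\QQ|\PP)\ge\big\langle\bar u_0+(1-\psi_0)h_0+\psi_Th_T\big\rangle_N-\av{h\,\partial_t\psi}-\int_0^T\cE_t\,dt .
\end{equation}
\end{lemma}
\begin{proof}
On bounded sets of configurations, the jump rates and $F$ are bounded, and $F$ is Lipschitz in $t$ by Lemma \ref{reg}. Since mass is conserved,
\[
\mathcal Z=\exp\Big(F_T(\eta_T)-F_0(\eta_0)-\int_0^T\big(\partial_tF+e^{-F}\mathcal L_Ne^F\big)(t,\eta_t)\,dt\Big)
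\]
has $\PP$-expectation $1$ given $\eta_0$. The entropy inequality gives
\[
H(\QQ|\PP)\ge\sum_x\big(h_0(x)+\bar u_0(x)\big)+\EE\log\mathcal Z,
\]
where the sum is the relative entropy of the initial law. The order of the sites changes at finitely many times. By \eqref{timelip}, $\partial_t\log f^\Lambda_t$ is integrable with mean $\int\partial_tf_t^\Lambda=0$, for almost every $t$. Thus $\EE\,\partial_tF_t=\sum_x\partial_t\psi_t(x)h_t(x)$. Also $\EE F_t=\sum_x\psi_t(x)h_t(x)$ and $\EE[e^{-F}\mathcal L_Ne^F]=N^d\cE_t$, which proves the claim.
\end{proof}

\begin{lemma}\label{apriori}
We have $\int_0^TD_t\,dt\le C$. For $0<q<1+\gamma$,
\begin{equation}\label{moments}
\langle\EE\eta_t^q\rangle_N\le C_q(1+D_t),\qquad\langle\EE\eta_t^\alpha\rangle_N\le C(1+D_t)N^{d-2}\log N .
\end{equation}
For every lattice vector $v\ne0$,
\begin{equation}\label{TV}
\av{\,\|f-R_{x,x+v}f\|_1}\le C(|v|/N)^{2/3}.
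\end{equation}
\end{lemma}
\begin{proof}
For $\psi=\frac12$ we have $\cE_t=-\frac12D_t$, and the first term of \eqref{eq:master} is nonnegative by \eqref{gibbs}. This is the first claim.

\step{Step 1. Long-range moves.} In this proof, for any two sites $x,y$, a prime denotes the replacement of $(a,b)=(\eta(x),\eta(y))$ by $(a',b')=(ps,(1-p)s)$, with $p\in[0,1]$. The measure $dp\,d\eta$ is symmetric in $(\eta,\eta')$. Put
\[
\cD_{xy}=\iint(a\wedge a')^{\alpha-1}\big(\sqrt{f'}-\sqrt f\big)^2dp\,d\eta .
\]
For neighbours, $|z|\le s$ and $\alpha\le2$ give
\begin{equation}\label{bath}
\iint s^{\alpha-1}\big(\sqrt{f'}-\sqrt f\big)^2dp\,d\eta\le C\cD_e .
\end{equation}
The exchange of $a$ and $b$ does not alter the law of $\eta'$. By the triangle inequality, \eqref{bath} therefore also holds with $\eta'$ replaced by the exchanged configuration.

For general $x,y$, carry $a$ next to $y$ by exchanges along a shortest path, resample, and carry $a'$ back. Each move preserves Lebesgue measure, and takes place on an edge of total length at least $a\wedge a'$. Cauchy--Schwarz and averaging over $x$ give
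\begin{equation}\label{long}
\langle\cD_{x,x+v}\rangle_N\le C(|v|/N)^2D .
\end{equation}
Since $(a,b)$ has a density bounded by $\lambda^2$, we have $\iint f1_{a\wedge a'<r}\le Cr$. For $r\le1$, it follows that $\|f-R_{xy}f\|_1\le2(\cD_{xy}/r)^{1/2}+Cr$. Optimising in $r$ gives \eqref{TV}.

\step{Step 2. Tails.} We may restrict $f$ to $\{|\eta|\le M_1N^d\}$, which only decreases $D$. Let $\mathsf t(K)=\langle\EE[\eta^{\alpha-1}1_{\eta>K}]\rangle_N$. This is bounded, and vanishes for $K>M_1N^d$. If $a>K$ and $\frac14<p<\frac34$, then $a',b'>K/4$ and $a'\ge a/4$. Using $f\le2f'+2(\sqrt{f'}-\sqrt f)^2$, we obtain
\[
\EE[a^{\alpha-1}1_{a>K}]\le4\,\EE\big[(a^{\alpha-1}+b^{\alpha-1})1_{a,b>K/4}\big]+16\,\cD_{xy}.
\]
For $K$ larger than a constant and at most $M_1N^d$, average this over $x$, and over the $\lceil256M_1N^d/K\rceil$ shortest nonzero vectors $v=y-x$. At most $4M_1N^d/K$ sites exceed $K/4$, so \eqref{long} yields
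\[
\mathsf t(K)\le\tfrac18\mathsf t(K/4)+CK^{-2/d}D .
\]
Since $4^{2/d}<8$, iteration gives $\mathsf t(K)\le CK^{-2/d}(1+D)$. Integrating against $K^{q-\alpha}dK$ over $[1,M_1N^d]$ proves \eqref{moments}, the second bound being the case $q=\alpha$.
\end{proof}

The next lemma makes the profile deterministic at almost every time, at no exponential cost. The profile may still oscillate rapidly in time; this is excluded in Section \ref{S6}.

\begin{lemma}\label{conc}
Let $\pi$ and $c_0$ be as in Theorem \ref{T2}, and let $A<\infty$. Along a subsequence, there is a Lipschitz tilt $\QQ$ such that
\begin{gather}
\limsup_N\big(N^{-d}H(\QQ|\PP)+A\,\EE\,\mathsf d(\pi^N,\pi)\big)\le c_0,\label{cost}\\
\EE\int_0^T\|\pi^N_t-\EE\pi^N_t\|_*\,dt\to0 .\label{det}
\end{gather}
\end{lemma}
\begin{proof}
Let $\QQ^1$ be the tilt by $\Psi^1=A\,\mathsf d(\pi^N,\pi)$. Along a subsequence, its normalisation is at least $e^{-N^d(c_0+o(1))}$. Let $\mathcal V$ be the sum of $|z|$ over all jumps. On $\{|\eta|\le M_1N^d\}$ we have $e^{|z|/N^d}-1\le C|z|/N^d$. The entropy inequality for the exponential martingale of $N^{-d}\mathcal V$, together with \eqref{moments}, gives
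\[
\EE_{\QQ^1}\big[N^{-d}\mathcal V1_{|\eta|\le M_1N^d}\big]\le H(\QQ^1|\PP)+CN^2\av{\EE_{\QQ^1}\eta^\alpha}\le CN^d\log N .
\]
A jump moves $\pi^N_t$ by at most $|z|N^{-d-1}$ in $\|\cdot\|_*$. So, with $\QQ^1$-probability at least $\frac12$, the path has mass at most $M_1$ and total variation at most $N^{d-1/2}$.

Sample such a path on a time grid of mesh $N^{1/4-d}$. Round each value to a set of $N$ measures which is $o(1)$-dense among those of mass at most $M_1$. This approximates the path to within $o(1)$ in $L^1_t(\|\cdot\|_*)$, by one of $e^{o(N^d)}$ step paths. Hence there is a deterministic path $\bar\pi^N$ such that $\Psi^2=\int_0^T\|\pi^N_t-\bar\pi^N_t\|_*dt$ is $o(1)$ with $\QQ^1$-probability at least $e^{-o(N^d)}$.

Let $\QQ$ be the tilt by $\Psi^1+\Psi^2$. It has the same normalisation as $\QQ^1$ up to a factor $e^{-o(N^d)}$, which gives \eqref{cost}. Also $\QQ(\Psi^2>\e)\le e^{-\e N^d+o(N^d)}$ for all $\e>0$, which gives \eqref{det}.
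\end{proof}

\section{Conditional Local Equilibrium}\label{S5}

In this section and the next, $\QQ$ is the tilt of Lemma \ref{conc}. Convergence \emph{in measure} and uniform integrability refer to the joint law of $(t,x,\eta_t)$, with $t$ and $x$ uniform. By \eqref{moments}, $\eta_t(x)$ and $\bar u_t(x)$ are uniformly integrable.

\begin{lemma}\label{LE}
\begin{enumerate}[label=\roman*)]
\item $\av{\,|\bar u(\cdot+v)-\bar u|\,}\to0$ as $|v|/N\to0$, uniformly in $N$.
\item Let $v$ be a unit lattice vector and $W=\{x,x+v,\dots,x+(n-1)v\}$. Then
\[
\lim_{n\to\infty}\limsup_N\av{\ \sup_{\Gamma\subset W^c}\EE\|p_{t,x}(\cdot\,|\eta_\Gamma)-q_{\bar u_t(x)}\|_{L^1}}=0 .
\]
\item If $\psi\in\cP$ and $\nabla\psi\not\equiv0$, then $\av{\,|h+1+\log\bar u|\,}\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Exchanging the lengths at $x$ and $y$ changes $f$ by at most $2\|f-R_{xy}f\|_1$. So i) follows from \eqref{TV} and uniform integrability.

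\step{Step 1. The mean over $W$.} Let $S_W$ be the sum of the lengths in $W$. We claim that $S_W/n-\bar u_t(x)\to0$ in measure as $N\to\infty$ and then $n\to\infty$.

Let $\varrho_\e$ be a smooth mollifier at scale $\e$. Choose $v_1,\dots,v_n$ independently, with weights proportional to $\varrho_\e(v_k/N)$. With probability tending to $1$, the sites $x+v_k$ are distinct and lie outside $W$. Exchange them with the sites of $W$. By \eqref{TV}, this changes $f$ by at most $Cn\e^{2/3}+o(1)$ on average, so we may replace $S_W/n$ by $\frac1n\sum_k\eta(x+v_k)$.

Given $\eta$, the latter is a sample mean with expectation $\eta^\e(x)$, the mollification of $\eta$. Truncating at $K$, the two differ on average by at most $CKn^{-1/2}+2\av{\EE\,\eta1_{\eta>K}}$. Next, $\eta^\e(x)-\EE\eta^\e(x)\to0$ in measure by \eqref{det}. Finally, $\EE\eta^\e$ is close to $\bar u$ by i). Letting $N\to\infty$, $\e\to0$, $n\to\infty$ and $K\to\infty$, in this order, proves the claim.

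\step{Step 2. Proof of ii).} By Jensen's inequality, it suffices to take $\Gamma=W^c$. By Lemma \ref{doeblin} and \eqref{TV}, we may replace $f$ by $R_Wf$, which has the same law of $(\eta_{W^c},S_W)$. Given these variables, $\eta(x)/S_W$ now has the Beta$(1,n-1)$ law. The conditional density of $\eta(x)$ is thus within $o_n(1)$ of $q_{S_W/n}$ in $L^1$. Step 1 and $\bar u\ge1/(2\lambda)$ give ii).

\step{Step 3. Proof of iii).} The densities in ii) have uniformly Lipschitz logarithms, and $\bar u$ is bounded in measure. So ii) improves to
\begin{equation}\label{unif}
\sup_{[0,L]}\big|\log p_{t,x}(\cdot\,|\eta_\Gamma)-\log q_{\bar u_t(x)}\big|\to0\quad\text{in measure}
\end{equation}
for each $L$, in the same limit and uniformly over deterministic choices of $\Gamma\subset W^c$.

By analyticity, $\nabla\psi\ne0$ almost everywhere. Outside a set of $(t,x)$ of arbitrarily small measure, $\psi_t$ therefore decreases strictly along one of the $2d$ segments $W$ once $N$ is large. Then \eqref{unif} applies to the set of sites preceding $x$. Now
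\[
0\le h+1+\log\bar u=\EE\log\frac{p_{t,x}(\eta(x)|\eta_{\prec x})}{q_{\bar u}(\eta(x))}.
\]
The integrand tends to $0$ in measure. It is bounded above by $\log(\lambda\bar u)+2\lambda\eta(x)$, which is uniformly integrable.
\end{proof}

\section{Proof of the Local Entropy Inequality}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
We pass to the limit in \eqref{eq:master}. The main task is to bound $\cE_t$ from above.

\step{Step 1. An inequality on one edge.} Fix $\psi\in\cP$, a time $t$ and an edge $e=\{x,x+e_i\}$. Let $\vartheta$ and $\vartheta+\delta$ be the smaller and larger values of $\psi_t$ on $e$, so that $\delta\le C/N$. Let $X_l$ be the change in $\log f^{\Lambda_l}$ at a jump. Then
\[
F'-F=\int_0^\vartheta X_l\,dl+B,\qquad B=\int_\vartheta^{\vartheta+\delta}X_l\,dl .
\]
For $\vartheta<l<\vartheta+\delta$, the set $\Lambda_l$ contains only one endpoint $x_+$ of $e$. In that case $X_l$ is the change in $\log p_{t,x_+}(\cdot\,|\eta_{\Lambda_l\setminus x_+})$. In particular, $B$ is antisymmetric and $|B|\le\lambda\delta|z|$.

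Let $\zeta$ be any antisymmetric function of $z$ and $B$. By Jensen's inequality,
\[
e^{F'-F}\le e^{\vartheta\zeta+B}\Big(\int_0^\vartheta e^{X_l-\zeta}dl+1-\vartheta\Big).
\]
For $l<\vartheta$, the set $\Lambda_l$ contains both endpoints of $e$, and $\zeta,B$ are functions of $(\eta_{\Lambda_l},z)$. Integrating out the other sites and reversing the jump gives
\[
\EE^e\big[e^{X_l}e^{B-(1-\vartheta)\zeta}\big]=\EE^e\big[e^{(1-\vartheta)\zeta-B}\big].
\]
The interior terms $X_l$ have now disappeared, and we obtain
\begin{equation}\label{edge}
\EE^e\big[e^{F'-F}-1\big]\le\vartheta\,\EE^e\big[e^{(1-\vartheta)\zeta-B}-1\big]+(1-\vartheta)\,\EE^e\big[e^{\vartheta\zeta+B}-1\big].
\end{equation}
Given $K\ge0$ and a continuous vector field $k(t,x)$, we choose
\[
\zeta=k_iz/N\quad\text{if }|z|\le K,\qquad\zeta=B/(1-\vartheta)\quad\text{if }|z|>K .
\]

\step{Step 2. Large jumps.} The jumps with $|z|>K$ contribute $(1-\vartheta)\EE^e[1_{|z|>K}(e^\zeta-1)]$ to the right side of \eqref{edge}. Pairing each jump with its reversal,
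\[
\EE^e\big[1_{|z|>K}(e^\zeta-1)\big]=\int_{|z|>K,\ \zeta>0}(1-e^{-\zeta})(fe^\zeta-f')\,d\mathfrak m_e .
\]
For $\zeta>0$ we have $fe^\zeta-f'\le\zeta e^\zeta f+2e^{\zeta/2}\sqrt f\,|\sqrt f-\sqrt{f'}|$. Consequently,
\begin{equation}\label{large}
N^2\EE^e\big[1_{|z|>K}(e^\zeta-1)\big]\le r_e+2(r_eN^2\cD_e)^{1/2},\qquad r_e=N^2\EE^e\big[1_{|z|>K}\zeta_+^2e^\zeta\big].
\end{equation}
If $\delta=0$, then $r_e=0$. Otherwise put $Y=B/\delta$. For $\vartheta<l<\vartheta+\delta$, write $p$ for the conditional density at $x_+$, extended by $0$ to negative arguments. Since $p\le\lambda$ and $1<\alpha\le2$,
\[
\EE^e\big[e^{X_l}(1+s)^{-2}\big]\le\EE\int_0^\infty\frac{da}{(1+a)^2}\int_{\mathbb R}c_\alpha|z|^{\alpha-2}p(a+z)\,dz\le C .
\]
By Jensen's inequality, the same bound holds with $Y$ in place of $X_l$. Let $\kappa=1/(2d+1)$. For large $N$ we have $N^2\zeta_+^2e^\zeta\le Ce^{\kappa Y}$, so H\"older's inequality gives
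\[
r_e\le C\,\EE^e\big[1_{s>K}(1+s)^{1/d}\big]^{1-\kappa}\le C\,\EE\big[1_{s>K}(1+s)^{\alpha-1+1/d}\big]^{1-\kappa}.
\]
The exponent $\alpha-1+1/d$ is less than $1+\gamma$, so \eqref{moments} applies. We draw two conclusions. First, the large jumps contribute at most $o_K(1)$ to $\int_0^T\cE_t\,dt$, where $o_K(1)\to0$ as $K\to\infty$ uniformly in $N$ and $k$. Second, the choice $K=0$ gives
\begin{equation}\label{crude}
\int_0^T\cE_t\,dt\le C .
\end{equation}
Here $C$, and how large $N$ must be, depend on $\psi$ only through upper bounds for $\|\nabla\psi\|_\infty$ and $(1-\sup\psi)^{-1}$.

\step{Step 3. Strong compactness.} Fix a nonconstant $\psi^0\in\cP$ which does not depend on time, and let $h$ be defined by its order. Apply \eqref{eq:master} to $\omega(t)\psi^0(x)$ and to $(1-\omega(t))\psi^0(x)$, where $\omega$ is any polynomial with values in $(0,1)$ on $[0,T]$. By \eqref{gibbs} and \eqref{crude},
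\[
\Big|\int_0^T\omega'(t)\langle\psi^0h_t\rangle_N\,dt\Big|\le C,
\]
uniformly in $\omega$ and in large $N$. Thus $\langle\psi^0h_t\rangle_N$ is bounded in $BV(0,T)$. By Lemma \ref{LE}iii), the sequence $\langle\psi^0\log\bar u_t\rangle_N$ is precompact in $L^1(0,T)$.

By linearity, the same holds for every trigonometric polynomial $\psi^0$. Each spatial Fej\'er mean of $\log\bar u$ is therefore precompact in $L^1_{t,x}$. By Lemma \ref{LE}i), these means approximate $\log\bar u$ uniformly in $N$. Using uniform integrability, we find a subsequence along which
\[
\bar u\to u\quad\text{and}\quad\log\bar u\to\log u\quad\text{in }L^1_{t,x},\qquad\EE\pi^N\to\pi^*\quad\text{in }\cX .
\]
Here $\pi^*_\bullet=u\,dt\,dx$, and all three components of $\pi^*$ have density at least $1/(2\lambda)$. By \eqref{cost} and convexity, $\mathsf d(\pi^*,\pi)\le c_0/A$.

\step{Step 4. Small jumps.} Fix $K$, and let $\psi\in\cP$ satisfy $\nabla\psi\not\equiv0$. Put $z_K=z1_{|z|\le K}$ and $b_K=NB1_{|z|\le K}$. Both are antisymmetric and bounded. By Taylor's formula, $N^2$ times the contribution of $\{|z|\le K\}$ to the right side of \eqref{edge} is
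\begin{equation}\label{taylor}
\vartheta(1-\vartheta)\Big(2k_iN\EE^e[z_K]+\tfrac12k_i^2\EE^e[z_K^2]\Big)+(1-2\vartheta)N\EE^e[b_K]+\tfrac12\EE^e[b_K^2]+O(N^{-1}).
\end{equation}
The mixed quadratic terms have cancelled. We claim that
\begin{equation}\label{identify}
\av{\EE^e\big[(b_K-\partial_i\psi\,z_K/\bar u)^2\big]}\to0 .
\end{equation}
If $\partial_i\psi\equiv0$, then $B=0$. Otherwise $\partial_i\psi\ne0$ almost everywhere. Outside a small set of $(t,x)$, the function $\psi_t$ then decreases strictly along the segment $W$ which starts at $x_+$ and passes through $e$. For $\vartheta<l<\vartheta+\delta$, the set $\Lambda_l\setminus x_+$ is disjoint from $W$. By \eqref{unif}, $X_l$ is asymptotic in measure to $-1/\bar u(x_+)$ times the amount gained by $x_+$, uniformly in $|z|\le K$. Since $N\delta-|\partial_i\psi|\to0$, Lemma \ref{LE}i) and bounded convergence prove \eqref{identify}. By \eqref{CS} and Lemma \ref{apriori}, we may therefore replace $b_K$ by $\partial_i\psi\,z_K/\bar u$ in both terms of \eqref{taylor}.

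It remains to find the limits of the moments of $z_K$. By \eqref{mom} and Lemma \ref{LE}, $\EE^e[z_K^2]\to2\sigma_K(u)$ boundedly and in measure. Also by \eqref{mom}, $N\EE^e[z_K]$ is the discrete derivative of $\EE\,\Phi_K(\eta(x))$, which converges to $\Theta_K(u)$. By \eqref{CS} this derivative is bounded in $L^2_{t,x}$, so it converges weakly to $\partial_i\Theta_K(u)$. We conclude that
\begin{equation}\label{limK}
\begin{split}
\limsup_N\int_0^T\cE_t\,dt\le o_K(1)+\iint\Big\{&\psi(1-\psi)\big(2k\cdot\nabla\Theta_K(u)+|k|^2\sigma_K(u)\big)\\
&+(1-2\psi)\frac{\nabla\psi\cdot\nabla\Theta_K(u)}u+|\nabla\psi|^2\frac{\sigma_K(u)}{u^2}\Big\}.
\end{split}
\end{equation}
By approximation, this holds for all bounded measurable $k$.

\step{Step 5. Conclusion.} By \eqref{CS}, $2k_iN\EE^e[z_K]-k_i^2\EE^e[z_K^2]\le N^2\cD_e$. Passing to the limit and optimising over $k$ gives $\iint|\nabla\Theta_K(u)|^2/\sigma_K(u)\le C$, uniformly in $K$. Since $\Theta_K'>0$, the truncations $u\wedge L$ lie in $L^2_tH^1_x$. Monotone convergence in $K$ gives $\iint u^{\alpha-3}|\nabla u|^2\le C$. So $u^\beta\in L^2_tH^1_x$, and $\pi^*$ is nondegenerate.

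In \eqref{limK}, take $k=-u^{-2}\nabla u\,1_{u+|\nabla u|\le L}$, and let $K\to\infty$ and then $L\to\infty$. Dominated convergence gives
\[
\limsup_N\int_0^T\cE_t\,dt\le-\iint\big(\psi(1-\psi)|\xi|^2-(1-2\psi)u^\beta\xi\cdot\nabla\psi-u^{2\beta}|\nabla\psi|^2\big).
\]
In \eqref{eq:master}, we treat the term $\av{h\,\partial_t\psi}$ by Lemma \ref{LE}iii). At the times $0$ and $T$ we use $h\ge-1-\log\bar u$ and the upper semicontinuity of $\langle\chi,\log u^0\rangle$. The constants add up to
\[
-\int(1-\psi_0)-\int\psi_T+\iint\partial_t\psi=-1 .
\]
Comparing with \eqref{total} and using \eqref{cost}, we obtain $\cH(\pi^*_0)+\Xi(\psi,\pi^*)\le c_0$. The functions $\psi$ used here are $C^1$-dense among all those with values in $[0,1]$. Since $A$ was arbitrary, the theorem follows.
\end{proof}

\section{Approximation by Smooth Paths}\label{S7}

The goal of this section is the following.

\begin{proposition}\label{approx}
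If $\pi$ is nondegenerate, then $\bar\cI(\pi)\le\cH(\pi_0)+\cJ(\pi)$.
\end{proposition}

Call $(u,j)$ a \emph{regular path} if $u$ is continuous and positive, $\nabla u,j\in L^2_{t,x}$, and $\partial_tu+\nabla\cdot j=0$. Regular paths can be concatenated, and time reversal preserves their action. Extend such a path by constants in time and mollify it, first in space and then in time. This shows that
\begin{equation}\label{regular}
\bar\cI(u)\le\tfrac12\big(\cH(u_0)+\cH(u_T)\big)+\cA(u,j).
\end{equation}
We first realise a jump by regular paths.

\begin{lemma}\label{jump}
Let $v,v'$ be smooth positive profiles of equal mass, and let $\e>0$. There is a regular path from $v$ to $v'$ with duration at most $\e$ and action at most $\frac12\|\log v-\log v'\|_{L^1}+\e$.
\end{lemma}
\begin{proof}
Choose a smooth $b$ with $0<b<v\wedge v'$ and
\[
\int\log(v/b)+\int\log(v'/b)\le\|\log v-\log v'\|_{L^1}+\e .
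\]
The excesses $v-b$ and $v'-b$ have the same mass $m$. We gather the first into spikes, move the spikes, and dissolve them into the second.

\step{Step 1. The spikes.} Let $\varphi$ be the probability density proportional to $(1-|x|^2)_+^4$. Put $\varphi_r=r^{-d}\varphi(\cdot/r)$ and $n=\lceil r^{2-d}\log^2r\rceil$. If $x_1,\dots,x_n$ are independent with density $(v-b)/m$, and $S=\frac mn\sum_i\varphi_r(\cdot-x_i)$, then
\[
E\|S-(v-b)*\varphi_r\|_{H^{-1}}^2\le Cn^{-1}r^{2-d}|\log r|\to0\qquad(r\to0).
\]
So we can fix points $x_i$ for which $\|b+S-v\|_{H^{-1}}\le\varsigma$, where $0<\varsigma=\varsigma(r)\to0$. Choose points $x_i'$ and a profile $S'$ in the same way for $v'$.

\step{Step 2. Moving the spikes.} Move each spike from $x_i$ to $x_i'$ at constant velocity in time $t'$. Write $B_i$ for the moving spikes and $S_t$ for their sum, so that the flux satisfies $|j|\le CS_t/t'$. Since $\alpha\le2$, Cauchy--Schwarz gives
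\[
\int|\xi[b+S_t]|^2\le C+C\sum_i\int\frac{|\nabla B_i|^2}{B_i}\le Cr^{-2}.
\]
Put $\kappa=\min(\alpha-1,\frac15)$, so that $\varphi^{-\kappa}$ is integrable on the unit ball. The spikes have height of order $(nr^d)^{-1}$, and $nr^d\le2r^2\log^2r$. Thus
\[
\int\frac{S_t^2}{(b+S_t)^{\alpha+1}}\le C\sum_i\int\frac{B_i}{(1+B_i)^\alpha}\le C\sum_i\int_{B_i>0}B_i^{-\kappa}\le C(nr^d)^{1+\kappa}\le Cr^{2+\kappa}.
\]
With $t'=r^{2+\kappa/2}$, the action is $O(r^{\kappa/2})$.

\step{Step 3. Dissolving the spikes.} Let $w_t$ solve \eqref{PME} with $w_0=b+S$. For positive $C^3$ data there is a global classical solution, and $w\ge\min b$ by the maximum principle \cite[Chapter 3]{Va}. Using the homogeneous $H^{-1}$ norm,
\[
\tfrac12\tfrac d{dt}\|w_t-v\|_{H^{-1}}^2=-\tfrac1\alpha\int(w_t-v)w_t^\alpha\le-\tfrac1\alpha\int(w_t-v)v^\alpha\le C\|w_t-v\|_{H^{-1}} .
\]
Hence $\|w_t-v\|_{H^{-1}}\le C\varsigma$ for $t\le\varsigma$. For such $t$, the action of the solution on $[0,t]$ is
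\[
\tfrac12\int_0^t\|\xi[w]\|_{L^2_x}^2=\tfrac12\int\log\frac{w_t}{w_0}\le\tfrac12\int\Big(\log\frac vb+\frac{w_t-v}v\Big)\le\tfrac12\int\log\frac vb+C\varsigma .
\]
In particular, we may stop at a time $t\le\varsigma$ at which $\|\xi[w_t]\|_{L^2_x}^2\le C/\varsigma$. Then interpolate linearly to $v$ in time $\varsigma^{3/2}$, with flux $\varsigma^{-3/2}\nabla(-\Delta)^{-1}(v-w_t)$. By \eqref{tri}, this last piece has action $O(\varsigma^{1/2})$.

The required path is the reversal of this path, followed by that of Step 2, followed by the corresponding path from $b+S'$ to $v'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $(\theta,\mu)$ be admissible in \eqref{EDI}, and let $u,u^0,u^T\ge c$. By \eqref{regular}, it suffices to construct regular paths converging to $\pi$, whose endpoint entropies and action are asymptotically at most $\cH(\pi_0)$, $\cH(\pi_T)$ and
\begin{equation}\label{target}
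\tfrac14\|\xi\|^2+\tfrac14\|\theta\|^2+\tfrac12\|\mu\| .
\end{equation}
The equation is easiest to mollify in the variable $\log u$. This loses mass, which we restore in Steps 2 and 3.

\step{Step 1. Mollification.} We construct smooth $u_n\ge c$, $\theta_n$ and $\mu_n$ such that $\int u_n(t)\le M$ for all $t$, and
\[
\partial_tu_n+\nabla\cdot j_n=u_n\mu_n,\qquad j_n=u_n^{1+\beta}\theta_n .
\]
They will satisfy $u_n\to u$, $u_n(0)\to u^0$ and $u_n(T)\to u^T$ in $L^1$, together with
\begin{equation}\label{moll}
\theta_n\to\theta,\quad\nabla\log u_n\to\nabla\log u\quad\text{in }L^2_{t,x},\qquad\limsup_n\iint_{u_n\le K}|\mu_n|\le\|\mu\|\quad\text{for all }K.
\end{equation}

Put $w=\log u$ and $q=u^\beta\theta$. Extend $w$ by $\log u^0$ for $t<0$ and by $\log u^T$ for $t>T$, and extend $q$ and $\theta\cdot\xi$ by $0$. Then \eqref{weak} says that $\partial_tw+\nabla\cdot q+\theta\cdot\xi=\mu$ on $\mathbb R\times\TTd$. Let $\tilde q=q1_{u\le K'}\in L^2_{t,x}$, and let a superscript $\e$ denote spatial mollification at scale $\e$. Then
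\[
\partial_tw^\e+\nabla\cdot\tilde q^\e+\tilde q^\e\cdot\nabla w^\e=\mu^\e+\big(\tilde q^\e\cdot\nabla w^\e-(\theta\cdot\xi)^\e\big)-\nabla\cdot(q-\tilde q)^\e .
\]
As $\e\to0$, the bracket converges in $L^1$ to $-\theta\cdot\xi\,1_{u>K'}$.

For the last term, let $v=(u^\beta-K'^\beta/2)_+$, so that $|q-\tilde q|\le2v|\theta|$. Suppose that $w^\e(t,x)\le1+\log K$, and that $K'$ is large in terms of $K$. Since $w\ge\log c$, Markov's inequality shows that $v$ vanishes on a fixed proportion of the ball $B_\e(x)$. Poincar\'e's inequality then gives
\[
|\nabla\cdot(q-\tilde q)^\e|(t,x)\le C\Big(\e^{-d}\int_{B_\e(x)}|\theta|^2\Big)^{1/2}\Big(\e^{-d}\int_{B_\e(x)}|\nabla v|^2\Big)^{1/2}.
\]
The integral of the right side is at most $C\|\theta\|\,\|\xi1_{v>0}\|$, which tends to $0$ as $K'\to\infty$.

Now mollify $w^\e$ and $\tilde q^\e$ in time at a scale $\e'$, and rescale $[-\e',T+\e']$ to $[0,T]$. Call the results $\log u_n$ and $u_n^\beta\theta_n$, with the flux adjusted for the rescaling, and define $\mu_n$ by the equation. Let $\e'\to0$, then $\e\to0$, then $K'\to\infty$, and take a diagonal sequence. This gives \eqref{moll}. By Jensen's inequality, $u_n$ is at most the corresponding mollification of $u$, which gives the mass bound and the convergence in $L^1$.

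\step{Step 2. Truncation at a moving level.} Fix $\e>0$. Since $d\ge2$, there is a positive function $P$, smooth on $\TTd\setminus\{0\}$ and tending to infinity at $0$, such that
\[
\int P+\|\xi[P]\|_{L^2_x}^2\le\e^2 .
\]
For example, take $P^\beta$ to be a small multiple of a function equal to $\log\log(1/|x|)$ near $0$. Write $\xi_n=\xi[u_n]$ and
\[
\mathsf e_n=|\mu_n|+|\theta_n|^2+|\xi_n|^2+|\xi[P]|^2 .
\]
By \eqref{moll}, $\limsup_n\iint_{u_n\le K}\mathsf e_n$ is bounded uniformly in $K$. Along a subsequence, the images of $\mathsf e_n\,dt\,dx$ under $u_n$ therefore converge vaguely to a finite measure $\mathfrak n$ on $[c,\infty)$. Define
\[
\Omega(L)=\int\Big(\frac rL\wedge1\Big)\mathfrak n(dr),\qquad\tilde\Omega(K)=\int\frac rK1_{r\le3K}\,\mathfrak n(dr).
\]
Then $\Omega(L)\to0$. Since $\int_1^\infty\tilde\Omega(K)\,dK/K<\infty$, we also have $\tilde\Omega(K)\log K\to0$ along a sequence $K\to\infty$. We only use $K$ from this sequence.

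Let $\tau$ be smooth and concave, with $\tau(r)=r$ for $r\le1$ and $\tau(r)=2$ for $r\ge3$. Put $\sT_\kappa(r)=\kappa\tau(r/\kappa)$. Then $\partial_\kappa\sT_\kappa(r)\ge0$, and it vanishes for $r\le\kappa$. Given $K>L>c$, set $U=u_n+P$ and
\begin{gather*}
M'=M+\tfrac12\int\big(P+\sT_L(P)\big),\qquad\kappa(t)=\max\Big\{\kappa\in[L,K]:\int\sT_\kappa(U_t)\le M'\Big\},\\
\hat u=\sT_{\kappa(t)}(U),\qquad\hat\jmath=\sT_{\kappa(t)}'(U)\,j_n,\qquad\delta(t)=M'-\int\hat u_t\ge0 .
\end{gather*}
The set defining $\kappa(t)$ contains $L$, because $\sT_L(U)\le u_n+\sT_L(P)$. Since $P$ is unbounded, $\partial_\kappa\int\sT_\kappa(U_t)\ge2|\{P>3K\}|>0$, so $\kappa$ and $\delta$ are Lipschitz. The functions $\hat u\ge c$ and $\hat\jmath$ are smooth in space, and
\[
\partial_t\hat u+\nabla\cdot\hat\jmath=\hat R+\dot\kappa\,\partial_\kappa\sT_\kappa(U),\qquad\hat R=\sT_\kappa'(U)u_n\mu_n+\sT_\kappa''(U)\nabla U\cdot j_n .
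\]
By \eqref{tri}, $|\hat R|\le Cu_n\mathsf e_n1_{u_n\le3\kappa}$. For almost every $t$, one of two cases holds:
\begin{itemize}
\item $\kappa<K$, $\delta=\dot\delta=0$ and $\dot\kappa\int\partial_\kappa\sT_\kappa(U)=-\int\hat R$;
\item $\kappa=K$, $\dot\kappa=0$ and $\dot\delta=-\int\hat R$.
\end{itemize}
On $\{U\le\kappa\}$ we have $\hat u=U$ and $\hat\jmath=j_n$, while elsewhere $\hat u\ge\kappa\ge L$. Concavity of $\tau$ gives $|\xi[\hat u]|\le|\xi[U]|1_{U\le3K}$. These observations and \eqref{moll} yield
\begin{equation}\label{hat}
\begin{aligned}
\limsup_n\iint\frac{|\partial_t\hat u+\nabla\cdot\hat\jmath|}{\hat u}&\le\|\mu\|+C\Omega(L),&\quad\limsup_n\|\xi[\hat u]\|&\le\|\xi\|+\sqrt T\e,\\
\limsup_n\iint\frac{|\hat\jmath|^2}{\hat u^{\alpha+1}}&\le\|\theta\|^2+C\Omega(L),&\limsup_n\int_0^T|\dot\delta|\,dt&\le CK\tilde\Omega(K).
\end{aligned}
\end{equation}

We also need the second case to be rare. Let $\delta_0=\frac12\int(P-\sT_L(P))>0$, which does not depend on $K$. If $\int\sT_K(u_t+P)\le M'$, then $\int(u_t+P-K)_+\ge\delta_0$. For large $K$, this forces $\int(u_t-K/2)_+\ge\delta_0/2$. By \eqref{GN}, $u\in L^{1+\gamma}_{t,x}$. Since $u_n\to u$ in $L^1_{t,x}$, it follows that
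\begin{equation}\label{rare}
\limsup_n|\{t:\kappa(t)=K\}|\le\frac{C}{\delta_0K^\gamma}\iint u^{1+\gamma}1_{u>K/2}=o(K^{-\gamma}).
\end{equation}

\step{Step 3. Storing the missing mass.} Fix a smooth, radially nonincreasing bump $b\ge0$ with $b^\beta$ smooth. For $0<\delta\le M'$, let $B_\delta=Kb(\cdot/r)$, with $r$ chosen so that $\int B_\delta=\delta$. Put $B_0=0$. By scaling, and because $B_\delta$ increases with $\delta$,
\begin{equation}\label{store}
\|\xi[B_\delta]\|_{L^2_x}^2\le CK^\gamma,\qquad\|\log(c+B_\delta)-\log(c+B_{\delta'})\|_{L^1}\le C|\delta-\delta'|\frac{\log K}K .
\end{equation}
Let $t_k=kT/m$. On $[t_k,t_{k+1}]$, follow the regular path
\[
v_t=\hat u_{t_k}-\int_{t_k}^t\nabla\cdot\hat\jmath\,dr+B_{\delta(t_k)},
\]
which has flux $\hat\jmath$ and mass $M'$. Its first two terms equal $\hat u_t+O(1/m)$ in $C^1$. The set $\{\kappa=K\}$ is closed and contains $\{\delta>0\}$. So by \eqref{tri} and \eqref{store}, the total action of these pieces is at most
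\[
\tfrac14\Big(\|\xi[\hat u]\|+\big(CK^\gamma|\{\kappa=K\}|\big)^{1/2}\Big)^2+\tfrac14\iint\frac{|\hat\jmath|^2}{\hat u^{\alpha+1}}+o_m(1).
\]
At time $t_{k+1}$, use Lemma \ref{jump} to pass to $\hat u_{t_{k+1}}+B_{\delta(t_{k+1})}$. By \eqref{store}, these jumps can be inserted with total duration $o_m(1)$ and total action at most
\[
\tfrac12\iint\frac{|\partial_t\hat u+\nabla\cdot\hat\jmath|}{\hat u}+C\frac{\log K}K\int_0^T|\dot\delta|\,dt+o_m(1).
\]

It remains to adjust the endpoints. Let $S$ be a smooth probability density with support of small measure. Choose it weakly close to the normalised singular part of $\pi_0$, if that part is nonzero. Start the path at $\hat u_0+\delta(0)S$, and jump to $\hat u_0+B_{\delta(0)}$. By Jensen's inequality, $\int\log(1+M'S/c)\to0$ as the support shrinks. So this jump has action at most $C(\log K)/K+o(1)$. Do the same at time $T$, and rescale time to $[0,T]$.

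\step{Step 4. Conclusion.} Let $m\to\infty$ and refine the choice of $S$. Then let $n\to\infty$, $K\to\infty$, $L\to\infty$ and $\e\to0$, in this order. By \eqref{hat} and \eqref{rare}, the action is asymptotically at most \eqref{target}.

Since $\sT_L(U)\le\hat u\le U$, we have $\hat u\to u$, $\hat u_0\to u^0$ and $\hat u_T\to u^T$ in $L^1$. Hence $\int_0^T\delta\,dt\to0$, while $\delta(0)$ and $\delta(T)$ converge to the singular masses of $\pi_0$ and $\pi_T$. The paths therefore converge to $\pi$ in $\cX$. Their initial entropy is at most $M'-1-\int\log\hat u_0$, which tends to $\cH(\pi_0)$, and the same holds at time $T$.
\end{proof}

\section{Proof of the Upper Bound}\label{S8}

We prove \eqref{UB} for $\rho=1$, with $\bar\cI$ in place of $\cI_\rho$. Let $\pi\in\cX$, and suppose that
\[
-c_0:=\inf_{\cU\ni\pi}\limsup_NN^{-d}\log\PP(\pi^N\in\cU)>-\infty .
\]
By Theorem \ref{T2} and Lemma \ref{dual}, $\pi$ is a limit of nondegenerate paths $\pi^*$ with $\cH(\pi^*_0)+\cJ(\pi^*)\le c_0$. By Proposition \ref{approx}, $\bar\cI(\pi^*)\le c_0$, and so $\bar\cI(\pi)\le c_0$ by lower semicontinuity. Covering by finitely many neighbourhoods gives the upper bound for compact sets.

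The sets $\{M\le M_1\}$ are compact in $\cX$, and the mass is an average of independent exponential variables. The laws of $\pi^N$ are therefore exponentially tight, and the bound extends to closed sets.

\section{Proof of the Lower Bound}\label{S9}

By the definition of $\bar\cI$, the next lemma gives \eqref{LB} for $\rho=1$, with $\bar\cI$ in place of $\cI_\rho$.

\begin{lemma}
Let $u>0$ and $g$ be smooth and solve \eqref{Sk} with $\mu=0$. For every neighbourhood $\cU$ of $u$,
\[
\liminf_NN^{-d}\log\PP(\pi^N\in\cU)\ge-\cH(u_0)-\tfrac14\|g\|_{L^2_{t,x}}^2 .
\]
\end{lemma}
\begin{proof}
\step{Step 1. The change of measure.} Fix $K$ and put $G=u^{1+\beta}g/(2\sigma_K(u))$. Under $\QQ$, multiply the rate of the jump $z$ on the edge $\{x,x+e_i\}$ by $1-N^{-1}G_i(t,x)z1_{|z|\le K}$. Start from $\nu^N_{u_0}$ conditioned on $|\langle\eta-u_0\rangle_N|\le N^{-1/2}$, an event whose probability tends to $1$. Write $\EE$ for expectation under $\QQ$, and $\mathsf s^i(x)=\mathsf s_K(\eta(x))+\mathsf s_K(\eta(x+e_i))$. By \eqref{mom},
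\begin{equation}\label{entQ}
N^{-d}H(\QQ|\PP)=\cH(u_0)+\tfrac12\sum_i\av{G_i^2\,\EE\,\mathsf s^i}+o(1).
\end{equation}

\step{Step 2. Local equilibrium.} Since $\av{\EE\eta}\le C$, the laws of $(t,x/N,\eta_t(x+\cdot))$ are tight. Pass to a subsequential limit, and disintegrate it into laws $\mathbf m_{t,x}$ on $[0,\infty)^{\mathbb Z^d}$.

Let $F$ be a bounded continuous local function, let $e$ be an edge, and let $\omega(t,x)$ be continuous. Let $V_t$ be $N$ times the sum of the translates of $(s\wedge1)(F-R_eF)$, weighted by $\omega$. The Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL} states that
\[
\log\EE_\PP\exp\int_0^TV_t(\eta_t)\,dt\le\int_0^T\sup_f\Big\{\int V_tf-\tfrac12N^2\sum_{e'}\cD_{e'}(f)\Big\}dt,
\]
where $f$ ranges over probability densities. By \eqref{bath}, $|\int V_tf|\le CN\sum_{e'}\cD_{e'}^{1/2}$, so the right side is $O(N^d)$. The entropy inequality, applied to $\pm V$, gives $\EE\int_0^TV_t\,dt=O(N^d)$.

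Dividing by $N^{d+1}$ shows that almost every $\mathbf m_{t,x}$ is invariant under every $R_e$. It is then exchangeable, and invariant under every $R_W$ by Lemma \ref{doeblin}. A law with this property is a mixture of i.i.d.\ exponential laws, possibly of mean zero \cite{DF}. Let $\varpi_{t,x}$ be the law of the mean, and put
\[
\mathsf V(t)=\int_0^t\int_{\TTd}\int(r-u)^2\,\varpi(dr).
\]

\step{Step 3. An $H^{-1}$ estimate.} Let $\nabla_N$ and $\Delta_N$ be the rescaled lattice gradient and Laplacian. Let $\phi_t$ be the mean-zero solution of $-\Delta_N\phi=\eta-u-\langle\eta-u\rangle_N$, and set $Y=\langle|\nabla_N\phi|^2\rangle_N$. The mean $\langle\eta-u\rangle_N$ is uniformly $o(1)$, and $\EE Y_0\to0$ by independence.

A jump $z$ on $\{x,y\}$ changes $Y$ by $2N^{-d}z(\phi(x)-\phi(y))+N^{-d-2}z^2\mathsf R$, where $\mathsf R\le1/d$ is the effective resistance of an edge. Using \eqref{mom} and the equation $\partial_tu=\frac1\alpha\Delta u^\alpha-2\nabla\cdot(\sigma_K(u)G)$, we find
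\begin{equation}\label{gron}
\begin{split}
\frac d{dt}\EE Y\le{}&\EE\langle\mathsf Q(\eta,u)\rangle_N+2\sum_i\EE\big\langle G_i\,\nabla_{N,i}\phi\,(\mathsf s^i-2\sigma_K(u))\big\rangle_N\\
&+o(1)\,\EE\big[1+Y+\langle\eta^\alpha\rangle_N\big],
\end{split}
\end{equation}
where $\mathsf Q(a,u)=2\mathsf s_\infty(a)-2(a-u)(\Phi_\infty(a)-u^\alpha/\alpha)$. Since $\frac1{\alpha+1}<\frac1\alpha$, we have $\mathsf Q\le C-ca^{\alpha+1}$. Gronwall's lemma therefore bounds $\sup_t\EE Y_t$ and $\av{\EE\eta^{\alpha+1}}$. In particular, $\av{\EE|\nabla_N^2\phi|^2}\le C$.

We may thus replace $\mathsf s^i$ in \eqref{gron} by its average over a box of fixed side $\ell$, with an error which vanishes as $N\to\infty$. Apply Young's inequality to that term, and let $N\to\infty$ and then $\ell\to\infty$. Since $\sigma_K$ is Lipschitz, its integral over $[0,t]$ is at most $C_\e\int_0^ty+\e\mathsf V(t)$ in the limit, where $y(t)=\limsup_N\EE Y_t$.

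The function $\mathsf Q$ is bounded above, and
\[
\int\mathsf Q(a,u)q_r(a)\,da=-\tfrac2\alpha(r-u)(r^\alpha-u^\alpha)\le-c(r-u)^2 .
\]
So the first term of \eqref{gron} contributes at most $-c\mathsf V(t)$. Choosing $\e$ small gives $y(t)+\frac c2\mathsf V(t)\le C\int_0^ty$, and hence $y=\mathsf V=0$.

\step{Step 4. Conclusion.} Since $y=0$, we have $\QQ(\pi^N\in\cU)\to1$. Since $\mathsf V=0$, the right side of \eqref{entQ} converges to
\[
\cH(u_0)+\frac14\iint\frac{u^{\alpha+1}|g|^2}{\sigma_K(u)} .
\]
By the entropy inequality, $\liminf_NN^{-d}\log\PP(\pi^N\in\cU)$ is at least the negative of this quantity. Now let $K\to\infty$.
\end{proof}

\section{From Large Deviations to Gradient Flow}\label{S10}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
\step{Step 1. Identification of the rate function.} Write $\cI^+(\pi)=\cH(\pi_0)+\cJ(\pi)$. Lemma \ref{lsc}, the lower semicontinuity of $\bar\cI$ and Proposition \ref{approx} give
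\[
\limsup_{\delta\downarrow0}\cI^+(\pi+\delta)\le\bar\cI(\pi)\le\liminf_{\delta\downarrow0}\bar\cI(\pi+\delta)\le\liminf_{\delta\downarrow0}\cI^+(\pi+\delta).
\]
So the limit \eqref{I} exists and $\cI_1=\bar\cI$. If $\pi$ is nondegenerate, then \eqref{total} is continuous along $\pi+\delta$ as $\delta\to0$. Lemma \ref{dual} then gives $\cI^+(\pi)\le\cI_1(\pi)$, and Proposition \ref{approx} gives equality. The sublevel sets are compact because $\bar\cI\ge M-1-\log M$.

For general $\rho$, the difference $\cH_\rho(\pi_0)-\cH(\pi_0)=\langle1/\rho-1,\pi_0\rangle+\int\log\rho$ is continuous on $\cX$. It also equals $-N^{-d}\log(d\nu^N_\rho/d\nu^N_1)$, up to $o(1)$. The local upper and lower bounds therefore carry over, and exponential tightness holds as before. This proves Theorem \ref{T1} and Theorem \ref{T3}i). Part ii) was proven in Lemma \ref{dual}.

\step{Step 2. Proof of iii).} Let $g=2u^{1+\beta}\nabla H$. This is the optimal control when $\mu=0$, so $\cJ_\MFT(u)=\frac14\|g\|^2\ge\cJ(u)$.

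If \eqref{crit} holds, then $\psi=u\,(\max_yH(t,y)-H)$ takes values in $[0,1]$, and $V_\psi=g/2$. Mollify $\psi$ in time and use the identity in \eqref{easy} with $\mu=0$. Lemma \ref{dual} then gives $\cJ(u)\ge\frac14\|g\|^2$.

If \eqref{crit} fails at $(t,x,y)$, choose a smooth $R$ with zero spatial mean which is negative near $(t,x)$, positive near $(t,y)$ and zero elsewhere. If its support is small enough, then $\iint RH>\iint R_-/u$. Let $g_1$ solve $\nabla\cdot(u^{1+\beta}g_1)=R$. The pair $(g+\e g_1,\e R/u)$ solves \eqref{Sk}, and has cost
\[
\tfrac14\|g\|^2-\e\iint RH+\e\iint R_-/u+O(\e^2).
\]
This is less than $\frac14\|g\|^2$ for small $\e>0$.

\step{Step 3. Proof of iv).} For the upper bound, stay at $v$ and jump at time $T$. That is, take $u=v$, $g=\xi[v]$ and $\mu=\delta_T(dt)\log(v'/v)\,dx$. The dynamic cost is at most $\int\log_+(v/v')+O(T)$.

For the lower bound, let $\psi$ be independent of time with values in $(0,1)$. Complete the square in \eqref{total}, and use $\int u^{2\beta}\le M^{2\beta}$. For every $\pi$ with the given endpoints and every $\delta\in(0,1)$, this gives
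\[
\cJ(\pi+\delta)\ge\int\psi\log\frac{v+\delta}{v'+\delta}-C_\psi T .
\]
Let $\delta\to0$ and $T\to0$, and then let $\psi$ approach the indicator of $\{v>v'\}$.
\end{proof}

\end{document}
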